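\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\PP{\mathbb P}
\def\Gm{\mathbb G_m}
\def\Qp{{\mathbb Q}_p}
\def\Qpa{\overline{\mathbb Q}_p}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cR{\mathcal R}
\def\cU{\mathcal U}
\def\cX{\mathcal X}
\def\D{\mathbf D}
\def\DdR{D_{\rm dR}}
\def\Dst{D_{\rm st}}
\def\Dcr{D_{\rm cris}}
\def\fh{\mathfrak h}
\def\fg{\mathfrak g}
\def\fs{\mathfrak s}
\def\fn{\mathfrak n}
\def\fa{\mathfrak a}

\DeclareMathOperator{\Geo}{Geo}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gal}{Gal}

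\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Extensions arising from geometry over $p$-adic fields]{Extensions of $p$-adic Galois representations\\ arising from geometry over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a de Rham representation of the absolute Galois group of a $p$-adic field, with semisimple Frobenius. We prove that $V$ is a subquotient of a Tate twist of the \'etale cohomology of an algebraic variety as soon as its composition factors are. The prime, the field, the dimension and the Hodge-Tate weights are arbitrary. When the connected algebraic monodromy group of $V$ is solvable, for instance when $V$ is ordinary, it follows that $V$ arises from geometry exactly when its Frobenius eigenvalues are Weil numbers.
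\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $p$ be a prime, $K$ a finite extension of $\Qp$ inside a chosen algebraic closure $\Qpa$, and $G_K=\gal(\Qpa/K)$. A quasiprojective variety $X$ over $K$ furnishes $p$-adic representations of $G_K$
$$H^i(X)(m)=H^i_{\text{\'et}}\bigl(X_{\Qpa},\Qp(m)\bigr),\qquad i\geq 0,\ m\in\Z .$$
Say that a $p$-adic representation \emph{arises from geometry} if it is a subquotient of one of these. The inverse problem asks for a description of such representations. It is the local counterpart of the Fontaine-Mazur conjecture~\cite{Fo-Ma}. For representations with semisimple Frobenius we reduce this problem to the irreducible case, and we solve it when the connected algebraic monodromy group is solvable.

\medskip
A representation $V$ arising from geometry satisfies the following conditions:
\begin{itemize}
\item[(1)] $V$ is de Rham
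\item[(2)] The Frobenius eigenvalues of $V$ are Weil numbers (see definition~\ref{Weildefn})
\item[(3)] Every composition factor of $V$ arises from geometry.
\end{itemize}
Frobenius acts here on the $(\varphi,N)$-module of $V$, and is expected to do so semisimply. Condition $(3)$ is a triviality. The question is whether geometry imposes anything, beyond $(1)$ and semisimplicity, on the way the composition factors are glued together.

\medskip
The known converse results are tied to special varieties. Volkov~\cite{Vo1} characterised, for odd $p$, the Tate modules of abelian varieties over $\Qp$ with tame potential good reduction, and deduced non-semisimple examples in~\cite{Vo2}. Bosco~\cite{Bo} treated elliptic curves over $\Q_3$ with potential good reduction, including the wild case. Volkov's method is to lift an abelian variety along a prescribed Hodge filtration. For general weights Griffiths transversality prevents one from prescribing the filtration in this way.

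As for extensions, Bloch and Kato~\cite{Bl-Ka} introduced the group $H^1_g(K,W)$ of de Rham extensions of $\Qp$ by $W$, and showed that for the Tate module of an abelian variety it is spanned by rational points. Kim~\cite{Ki} proved a nonabelian density theorem of this kind for unipotent fundamental groups of curves, and Asakura~\cite{As} proved the surjectivity of the regulator on $K_2$ of Tate curves over certain $p$-adic fields. In general regulators do not suffice. Asakura and Saito~\cite{As-Sa} showed that for a generic surface $X\subset\PP^3_K$ of degree at least $5$ the regulator of $\mathrm{CH}^2(X,1)$ has no component in the primitive part of $H^2(X)(2)$. We prove that there is nevertheless no further condition on the Galois representations.

\begin{mthm}[see theorem~\ref{mainthm}]
Let $V$ be a de Rham representation of $G_K$ with semisimple Frobenius. Then the conditions
\begin{itemize}
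\item[(i)] $V$ arises from geometry
\item[(ii)] Every composition factor of $V$ arises from geometry
\end{itemize}
are equivalent. If the Zariski closure of the image of $G_K$ has a solvable identity component, they are also equivalent to
\begin{itemize}
\item[(iii)] The Frobenius eigenvalues of $V$ are Weil numbers
\end{itemize}
and when they hold $V$ arises from a smooth affine variety defined over $\Q$.
\end{mthm}

In particular an ordinary representation with distinct Hodge-Tate weights arises from geometry if and only if it satisfies $(2)$ (corollary~\ref{ordcor}). The proof also shows that every class in $H^1_g\bigl(K,H^i(X)(m)\bigr)$ arises from geometry when $X$ is smooth projective with good reduction and $i\neq 2m$ (corollary~\ref{BKcor}). Neither statement needs a semisimplicity hypothesis. We do not determine which irreducible representations arise from geometry beyond the potentially abelian ones.

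\medskip
The main step is to embed a given representation $W$ arising from geometry, up to subquotients, in another one where the image of the Bloch-Kato exponential of $W$ dies. We use the homology of an open subset of $\A^r$ relative to a grid, made of $d$ parallel hyperplanes in each of the $r$ coordinate directions, with coefficients in a product of elliptic curves. When these are Tate curves at the $d^r$ vertices, each vertex carries a Galois invariant vector. The rest of the homology has dimension $O(d^{r-1})$, so the relative homology itself has many invariants. We then move the grid. For a general position, differentiating the period map shows that the exponential vanishes on the image of these invariants under the Lie algebra of the monodromy group. A topological argument shows that this image contains the homology of the open set.

Several ideas are borrowed. The passage from complex monodromy to $p$-adic period maps follows Kim~\cite{Ki} and Lawrence and Venkatesh~\cite{La-Ve}. Its extension to bad reduction is due to Shimizu~\cite{Sh} and to Betts and Stix~\cite{Be-St}. Cutting an affine variety into cells by hypersurfaces is in the spirit of Beilinson and Nori, see~\cite{No}. What we believe to be new is the combination of the vertex count with the monodromy of the grid.

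\medskip
Section~\ref{sec:geo} collects properties of representations arising from geometry. We reduce to hypersurface complements in~\ref{sec:hyp} and settle the case of characters in~\ref{sec:char}. Section~\ref{sec:fam} concerns families and relates the exponential to monodromy (proposition~\ref{expprop}). Grids are defined in section~\ref{sec:grids}, and their monodromy is studied in~\ref{sec:vertex} and~\ref{sec:blocks}. Section~\ref{sec:ext} treats the image of the exponential in~\ref{sec:eff} (theorem~\ref{expthm}), semistable extensions in~\ref{sec:st}, and the main theorem in~\ref{sec:thm}.

\section{Representations arising from geometry}
\label{sec:geo}
We fix embeddings $\overline{\Q}\subset\Qpa\hookrightarrow\C$. Varieties are reduced and quasiprojective, possibly reducible. Representations are continuous and finite dimensional over $\Qp$.

\subsection{De Rham representations}
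We use the covariant functors $\Dcr$, $\Dst$, $\DdR$. A de Rham representation $V$ becomes semistable over a finite extension $K'$ of $K$ (\cite{Be}). If the residue field of $K'$ has $q=p^f$ elements, then $\varphi^f$ acts linearly on $\Dst(V_{\mid G_{K'}})$. We call this operator the Frobenius of $V$.

\begin{defn}
\label{Weildefn}
A \emph{Weil number} of weight $w\in\Z$ relative to $q$ is an algebraic number, integral over $\Z[1/p]$, whose complex conjugates all have modulus $q^{w/2}$.
\end{defn}

Having semisimple Frobenius does not depend on $K'$. Neither does having Weil numbers as Frobenius eigenvalues, where the weights may differ from one eigenvalue to another.

For $V$ de Rham, Bloch and Kato (\cite{Bl-Ka} \S3) define a map $\exp:\DdR(V)\rightarrow H^1(K,V)$, functorial in $V$ and compatible with restriction to finite extensions. One has
\begin{equation}
\label{BK}
\begin{split}
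H^0(K,V)&=\Dcr(V)^{\varphi=1}\cap\Fil^0\DdR(V),\\
\Ker(\exp)&=\Dcr(V)^{\varphi=1}+\Fil^0\DdR(V).
\end{split}
\end{equation}
The image $H^1_e(K,V)$ of $\exp$ consists of the extensions $0\to V\to E\to\Qp\to 0$ for which $1$ lifts to $\Dcr(E)^{\varphi=1}$.

\subsection{Hypersurface complements}
\label{sec:hyp}
It costs nothing to keep track of a field of definition.

\begin{defn}
Let $k$ be a subfield of $K$. We write $\Geo_k(K)$ for the class of representations of $G_K$ isomorphic to a subquotient of some $H^i(X)(m)$, with $X$ a variety over $k$.
\end{defn}

\begin{lem}
\label{permlem}
\begin{itemize}
\item[(a)] $\Geo_k(K)$ is stable under subquotients, Tate twists, tensor products and direct sums.
\item[(b)] If $k'\subseteq K$ is algebraic over $k$ then $\Geo_{k'}(K)=\Geo_k(K)$.
\item[(c)] If $K'/K$ is finite then $V\in\Geo_k(K)$ if and only if $V_{\mid G_{K'}}\in\Geo_k(K')$.
\end{itemize}
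\end{lem}

\begin{proof}
(a) Tensor products are handled by the K\"unneth formula. Also $H^i(X)(m)$ is a summand of $H^{i+1}(X\times\Gm)(m+1)$ and of $H^{i+2}(X\times\PP^1)(m+1)$. As $(1,1)$ and $(2,1)$ form a basis of $\Z^2$, two representations can be realised with the same $(i,m)$, and we take a disjoint union.

(b) A variety over $k'$ comes from a variety $X$ over a finite extension $k''$ of $k$, and $X\otimes_{k''}K$ is open and closed in $X\otimes_kK$.

(c) If $V_{\mid G_{K'}}$ is a subquotient of $H^i(X)(m)$ then $V\subseteq\Ind V_{\mid G_{K'}}$ is a subquotient of $H^i(X)(m)\otimes\Ind\Qp$. The last factor is a summand of $H^0(\Spec L)$ for a number field $L$ with $K'=LK$.
\end{proof}

We shall use twice a familiar construction. Let $s$ be a section of a line bundle on a variety $Y$ and $j$ the inclusion of the locus $s\neq0$. Let $\pi$ be the family of affine conics $uu'=s$ over $Y$, with $u$ in the line bundle and $u'\in\A^1$. It is the complement, in a proper family, of two sections along which this family is smooth. Hence $R\pi_*$ satisfies base change and the projection formula. The fibres are $\Gm$ where $s\neq 0$ and are acyclic elsewhere, and $(s,1)$ is a section, so
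\begin{equation}
\label{conic}
R\pi_*\Qp\simeq\Qp\oplus j_!\Qp(-1)[-1].
\end{equation}
If the line bundle is trivial, exchanging $u$ and $u'$ acts by $1$ on $R^0\pi_*$ and by $-1$ on $R^1\pi_*$.

\begin{lem}
\label{hyplem}
Every $V\in\Geo_k(K)$ is a subquotient of $H^n(U)(m)$, where $n,m\geq1$ and $U$ is the complement of a hypersurface in $\A^n_k$. The class $\Geo_k(K)$ is stable under duality.
\end{lem}

\begin{proof}
We ignore Tate twists until the last step. Let $V\neq0$ be a subquotient of $H^i(X)$, with $i\geq1$ as we may assume. By Jouanolou's device~\cite{Jo} some affine space bundle over $X$ is an affine variety, so we may take $X$ closed in an affine space $\A$, with $X\neq\A$. Embedded resolution gives
$$H^i(X)\simeq H^{i+1}(\A,X)\simeq H^{i+1}(Y,Z)$$
with $Y$ smooth and $Z=Z_1\cup\dots\cup Z_b$ a strict normal crossing divisor. Let $Y'\to Y$ be the fibre product of the families of conics attached to the canonical sections of the $\mathcal O(Z_\alpha)$. It is smooth, because local equations of the $Z_\alpha$ through a point are part of a coordinate system. By~\eqref{conic}, $H^{i+1}(Y,Z)$ is a summand of $H^{i+1+b}(Y')$.

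Using Jouanolou's device again, we may thus assume $X$ smooth and closed of pure codimension $c\geq1$ in an affine space $\A$, with equations $f_1,\dots,f_s$. The Gysin sequence makes $H^i(X)$ a quotient of $H^{n-1}(\A\setminus X)$, where $n=i+2c$. The smooth hypersurface $Q\subset\A\times\A^s$ defined by $\sum u_lf_l=1$ is an affine space bundle over $\A\setminus X$. By the Gysin sequence again $H^{n-1}(Q)$ is a quotient of $H^n(U')$, where $U'$ is the complement of $Q$. In particular $n\leq\dim U'$. By the Lefschetz theorem for hypersurface complements~\cite{Ha-Le}, $H^n(U')$ injects into $H^n(U)$, where $U$ is the intersection of $U'$ with a general affine subspace of dimension $n$. Finally, replacing $U$ by $U\times\Gm$ increases both $n$ and $m$ by one.

For duality put $Z=\PP^n\setminus U$. The dual of $H^n(U)$ is $H^n(\PP^n,Z)(n)$. The variety $X=(\PP^n\times\{0,1\})\cup(Z\times\A^1)$ retracts onto $\PP^n\times\{0\}$, and $H^n(X,\PP^n\times\{0\})\simeq H^n(\PP^n,Z)$. So the latter group is a summand of $H^n(X)$.
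\end{proof}

Objects of $\Geo_k(K)$ are de Rham, for instance by lemma~\ref{hyplem} and \cite{DLLZ} Thm.1.1. It is well known that their Frobenius eigenvalues are Weil numbers. Indeed, by resolution of singularities and alterations~\cite{dJ} it suffices to consider projective varieties with strictly semistable reduction. For these one combines the semistable comparison theorem~\cite{Ts} with the weight spectral sequence~\cite{Mo} and the purity of crystalline cohomology~\cite{Ka-Me}.

\subsection{Characters}
\label{sec:char}
The following is an application of the Honda-Tate theory, presumably known to the experts.

\begin{prop}
\label{charprop}
Let $V$ be de Rham, with Weil numbers as Frobenius eigenvalues. If $\Qpa\otimes V$ is a direct sum of characters then $V\in\Geo_{\Q}(K)$.
\end{prop}

\begin{proof}
Call a character with values in a finite extension of $\Qp$ geometric if the underlying $\Qp$-representation lies in $\Geo_{\Q}(K)$. Such characters form a group. We must show that it contains each de Rham character $\chi$ whose Frobenius eigenvalue is a Weil number. We enlarge $K$ freely, by lemma~\ref{permlem}(c), and write $q$ for the order of its residue field.

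Suppose first that $\chi$ is unramified and that its eigenvalue $\alpha$ is an algebraic integer of weight $1$. By Honda's theorem~\cite{Ta} a power of $\alpha$ is a Frobenius eigenvalue of the reduction of a CM abelian variety $A$ defined over a number field. The $p$-adic \'etale $H^1$ of the reduction is an unramified subrepresentation of $H^1(A)$, whose eigenvalues are the Frobenius eigenvalues that are units in $\Qpa$. Since $\alpha$ is such a unit, $\chi$ is geometric.

Now let $\chi$ be unramified with arbitrary Weil eigenvalue $\alpha$. Take a CM field $L\subset\overline{\Q}$ containing $\alpha$ and an imaginary quadratic field in which $p$ splits. The prime $\mathfrak p$ of $L$ induced by $\Qpa$ differs from $\bar{\mathfrak p}$. Let $e$ be its ramification index and write $\mathfrak p^h=(\beta)$. Then $\pi=p^h(\bar\beta/\beta)^e$ is an integral Weil number of weight $1$ relative to $p^{2h}$. It is a unit at $\mathfrak p$ and at no other prime above $p$. Enlarging $K$ and replacing $\pi$ and $\alpha$ by powers, we arrange that $\pi$ has weight $1$ relative to $q$. By the first case we may divide $\alpha$ by a power of $\pi$ and assume $\alpha\bar\alpha=1$. As $\alpha$ is a unit at $\mathfrak p$, the number $\pi'=\alpha\pi^n$ is integral for large $n$. Both $\pi'$ and $\pi^n$ have weight $1$ relative to $q^n$. Over the unramified extension of degree $n$ the eigenvalue of $\chi$ is $(\pi'/\pi^n)^n$, so $\chi$ is geometric.

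In general we may assume that $K/\Qp$ is Galois and contains the values of $\chi$. On an open subgroup of inertia $\chi$ equals $\prod_\sigma(\sigma\circ\lambda)^{n_\sigma}$, with $\lambda$ a Lubin-Tate character of $K$, $\sigma\in\gal(K/\Qp)$ and $n_\sigma\in\Z$ (\cite{Se} III, Appendix). Choose a CM field $L$ dense in $K$ such that the induced prime satisfies $\mathfrak p\neq\bar{\mathfrak p}$. Choose a CM type in which the only embedding inducing $\mathfrak p$ is the inclusion. If $A$ is an abelian variety of this type over a number field, then $A[\mathfrak p^\infty]$ is potentially a Lubin-Tate group up to unramified twist. Its Tate module is a geometric character $\lambda'$ that agrees with $\lambda$ on an open subgroup of inertia. So $\chi\prod_\sigma(\sigma\circ\lambda')^{-n_\sigma}$ is potentially unramified with Weil eigenvalue, and the previous case applies.
\end{proof}

\section{Families of de Rham representations}
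\label{sec:fam}
In this section $T$ is a dense open subset of an affine space over $K$.

\subsection{The Gauss-Manin connection}
A $\Qp$-local system $\cL$ on a smooth $K$-variety $X$ is de Rham if its stalks at closed points are. We use the following results (\cite{Li-Zh} Thm.3.9, \cite{DLLZ} Thm.1.1). There is an exact tensor functor $\D$ from de Rham local systems to algebraic vector bundles with integrable connection, filtered by subbundles. It commutes with pullback and is $\DdR$ over a point. The representation $H^i(X_{\Qpa},\cL)$ is de Rham and there is a natural isomorphism
\begin{equation}
\label{comp}
\DdR\bigl(H^i(X_{\Qpa},\cL)\bigr)\simeq H^i_{\rm dR}\bigl(X,\D(\cL)\bigr).
\end{equation}
We write $\D(\cL)^\nabla$ for the complex local system of horizontal sections of $\D(\cL)$ on $X(\C)$. The next lemma is standard for proper families, but ours will not be proper.

\begin{lem}
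\label{GMlem}
Let $f:\cX\to T$ be a smooth morphism of varieties, with a finite group acting on $\cX$ over $T$. After shrinking $T$, the sheaf $\cL=R^if_*\Qp$ is a de Rham local system and there is an equivariant isomorphism $\D(\cL)^\nabla\simeq R^if_*\C$.
\end{lem}

\begin{proof}
Shrink $T$ so that the \'etale, Betti and de Rham direct images are local systems or vector bundles, and commute with base change. Then $\cL$ is de Rham by~\eqref{comp}, and $R^if_*\C$ is the sheaf of horizontal sections of $H^i_{\rm dR}(\cX/T)$. The fundamental group of a general line section of $T(\C)$ surjects onto that of $T(\C)$, so we may assume that $T$ is an affine curve.

The Leray spectral sequence then gives a surjection of de Rham representations
$$H^i(\cX_{\Qpa},f^*\cL^\vee)\longrightarrow H^0(T_{\Qpa},\cL^\vee\otimes\cL).$$
Apply $\DdR$ and lift the identity of $\cL$. By~\eqref{comp} we obtain a class in $H^i_{\rm dR}\bigl(\cX,f^*\D(\cL)^\vee\bigr)$, hence a horizontal map $\D(\cL)\to H^i_{\rm dR}(\cX/T)$. By naturality of~\eqref{comp} its fibre at $a\in T(K)$ is the comparison isomorphism of $\cX_a$. Being bijective and equivariant at one point, it is so everywhere.
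\end{proof}

\subsection{Monodromy and the exponential}
Let $\cL$ be a de Rham local system on $T$ and $a\in T(K)$. On a small closed polydisc $\Delta$ around $a$ the connection of $\D(\cL)$ has a basis of horizontal sections. For $b\in\Delta(K)$, parallel transport
$$\tau_b:\DdR(\cL_b)\xrightarrow{\sim}\DdR(\cL_a)$$
is then induced by an isomorphism of $(\varphi,N,G_K)$-modules $D_{\rm pst}(\cL_b)\simeq D_{\rm pst}(\cL_a)$. This is \cite{Be-St} Thm.3.22, which rests on~\cite{Sh}. In particular $\tau_b$ respects the subspaces $\Dcr^{\varphi=1}$.

Let $\fh_a$ be the Lie algebra of the Zariski closure of the monodromy group of $\D(\cL)^\nabla$ at $a$. It acts on $\C\otimes_K\DdR(\cL_a)$, a space containing $H^0(K,\cL_a)$.

\begin{prop}
\label{expprop}
Every nonempty $p$-adic open set $\cU\subseteq T(K)$ contains a nonempty open set $\cU'$ with the following property. For $a\in\cU'$ there is a $K$-subspace $S\subseteq\DdR(\cL_a)$ such that
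$$\exp(S)=0\qquad\text{and}\qquad\fh_a\cdot H^0(K,\cL_a)\subseteq\C\otimes_KS.$$
\end{prop}

\begin{proof}
Let $\cU'$ be the set of points of $\cU$ where $\dim H^0(K,\cL_a)$ is minimal, and take $a\in\cU'$. Put $D=\DdR(\cL_a)$ and $J=\Dcr(\cL_a)^{\varphi=1}$. Choose a $K$-linear decomposition $D=\Fil^0\oplus D'$, with projections ${\rm pr}^0$ and ${\rm pr}'$, and view $\mathsf A=\Hom_K(\Fil^0,D')$ as an affine space. For $t$ near $0$ the subspace $\tau_{a+t}\bigl(\Fil^0\DdR(\cL_{a+t})\bigr)$ is the graph of an element $\theta(t)\in\mathsf A$. Here $\theta$ is a convergent power series over $K$ and $\theta(0)=0$. For $\eta\in\mathsf A$ consider the $\Qp$-linear map
$$\psi_\eta={\rm pr}'-\eta\circ{\rm pr}^0\ :\ J\longrightarrow D'.$$
By~\eqref{BK} the kernel of $\psi_{\theta(t)}$ is isomorphic to $H^0(K,\cL_{a+t})$. By semicontinuity and minimality $\psi_{\theta(t)}$ has constant rank $\rho$ for $t$ near $0$. In particular $\cU'$ is open.

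Let $I\subset K[\mathsf A]$ be the ideal of polynomials $g$ with $g\circ\theta=0$, and let $\Theta\subseteq\mathsf A$ be the tangent space at $0$ of its zero scheme. We claim that if a $\Qp$-polynomial function $g$ on $\mathsf A$ vanishes at $\theta(t)$ for all small $K$-rational $t$, then its differential at $0$ vanishes on $\Theta$. Let $\sigma$ run over the embeddings of $K$ in $\Qpa$ over $\Qp$, and write $g(\eta)=\tilde g\bigl((\sigma\eta)_\sigma\bigr)$ with $\tilde g\in\bigotimes_\sigma\Qpa[\mathsf A^\sigma]$. The $\sigma$'s are linear coordinates on $\Qpa\otimes_{\Qp}K$, so the series $\tilde g\bigl((\theta^\sigma(t_\sigma))_\sigma\bigr)$ vanishes identically in independent variables $t_\sigma$. The map
$$\bigotimes_\sigma\Qpa[\mathsf A^\sigma]/I^\sigma\longrightarrow\bigotimes_\sigma\Qpa[[t_\sigma]]\longrightarrow\Qpa[[(t_\sigma)_\sigma]]$$
is injective. Hence $\tilde g$ lies in the ideal generated by the $I^\sigma$, which proves the claim.

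Apply the claim to the minors of size $\rho+1$ of $\psi_\eta$. Since $\psi_0$ has rank $\rho$, the vanishing of their differentials in the direction $\eta$ means that $\eta(\Ker\psi_0)\subseteq\im\psi_0$. Therefore
$$\eta(z)\in J+\Fil^0=\Ker(\exp)\qquad\text{for all }\eta\in\Theta,\ z\in H^0(K,\cL_a).$$
Let $S$ be the additive group generated by $\Fil^0$ and these $\eta(z)$. It is killed by $\exp$, and it is a $K$-subspace because $\Theta$ is.

It remains to compare $\Theta$ with $\fh_a$. The formal series $\theta$ is determined by the filtered algebraic connection, so it is also the Taylor series at $a$ of the complex period map. This map goes from the universal cover of $T(\C)$ to a Grassmannian of $\C\otimes_KD$. By analytic continuation, the Zariski closure of its image is defined in the chart $\mathsf A_\C$ by $\C\otimes_KI$. This closure is stable under the monodromy group, hence under the Zariski closure of that group. So for $u\in\fh_a$ the restriction of ${\rm pr}'\circ u$ to $\C\otimes_K\Fil^0$ belongs to $\C\otimes_K\Theta$. It follows that $uz\in\C\otimes_KS$ for $z\in H^0(K,\cL_a)$.
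\end{proof}

\section{Grids}
\label{sec:grids}

\subsection{An elliptic pencil}
Put $f(x)=x(x-1)(x-p^5)$ and let $E_0/\Q$ be the elliptic curve $y^2=f(x)$. Its $j$-invariant is not $p$-integral, so it becomes a Tate curve over a finite extension of $\Qp$. Recall that the $H^1$ of a Tate curve contains the trivial representation. The family below is usually called Inose's pencil.

\begin{lem}
\label{pencillem}
There are a dense open $C\subset\A^1_\Q$ and an elliptic curve $g:\cE\to C$ with nonconstant $j$-invariant such that, for $K$ large enough and $\cH=R^1g_*\Qp$:
\begin{itemize}
\item[(a)] $\cE_t$ is a Tate curve over $K$ for $t$ in a nonempty open subset of $C(K)$, and
\item[(b)] $\Qp(-1)$ is a subquotient of $H^1(C,\cH^\vee)^\vee$.
\end{itemize}
\end{lem}

\begin{proof}
Take the plane cubics $t^2f(x)=f(x')$, with origin $(0,0)$, over the set $C$ of those $t\neq0$ for which they are smooth. For $t\neq0$ they are smooth at infinity, and singular points satisfy $f'(x)=f'(x')=0$. So $C$ is dense. As $f'$ has simple roots, the cubic at $t=1$ is singular with only nodes. Thus $j$ has a pole at $t=1$, and nearby fibres become Tate curves over a finite extension. Being a Tate curve is an open condition on $t\in C(K)$, whence (a).

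Setting $t=y'/y$ shows that $\cE$ is birational to $(E_0\times E_0)/\pm1$. So the $H^2$ of a smooth compactification of $\cE$ differs from $H^2(E_0\times E_0)$ by copies of $\Qp(-1)$, for $K$ large, and it has a trivial composition factor. The kernel of the restriction to $H^2(\cE)$ is spanned by divisor classes, and $H^2(\cE)$ is an extension of $\Qp(-1)$ by $H^1(C,\cH)$. Hence $\Qp$ is a subquotient of $H^1(C,\cH)$. Since $\cH^\vee=\cH(1)$ we obtain (b).
\end{proof}

\subsection{Definition of grids}
\label{sec:defgrids}
Assume $K$ is large as in lemma~\ref{pencillem}. Fix $n,m\geq1$ and a hypersurface complement $U\subset\A^n_k$. Put
$$r=n+m,\qquad\Omega=U\times C^m\subset\A^r_k,\qquad\cF=\Qp\boxtimes\cH\boxtimes\dots\boxtimes\cH .$$
Homology of subvarieties of $\Omega$ is always taken with coefficients in $\cF$, that is, it is the dual of geometric cohomology with coefficients in $\cF^\vee$. By the K\"unneth formula
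\begin{equation}
\label{Pdef}
P\underset{\text{def}}{=}H_r(\Omega)=H^n(U)^\vee\otimes\bigl(H^1(C,\cH^\vee)^\vee\bigr)^{\otimes m}.
\end{equation}
Calligraphic letters denote \'etale local systems, and the corresponding roman letters their Betti analogues with complex coefficients. We write $P_\C$ for the Betti analogue of $P$.

Since $j$ is nonconstant, the Zariski closure $\mathsf G$ of the monodromy group of $F$ is the image of ${\rm SL}_2^m$ in ${\rm GL}\bigl((\C^2)^{\otimes m}\bigr)$. It is connected and semisimple, and acts irreducibly and nontrivially. Call a line $\ell\subset\A^r_\C$ \emph{general} if $\pi_1(\ell\cap\Omega(\C))$ surjects onto $\pi_1(\Omega(\C))$. By Zariski's theorem (see~\cite{Ha-Le}) this holds on a dense open set of lines. We may therefore fix $k$-linear coordinates $x_1,\dots,x_r$ on $\A^r$ such that, for each $i$, a dense open set of the lines parallel to the $i$th axis are general.

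\begin{defn}
Let $d\geq2$. The \emph{grid} attached to $a=(a_{i,l})\in\A^{rd}$, where $1\leq i\leq r$ and $1\leq l\leq d$, is
$$Y_a=\Omega\cap\bigcup_{i,l}\{x_i=a_{i,l}\}.$$
For $I\subseteq\{1,\dots,r\}$ and $v\in\{1,\dots,d\}^I$ the \emph{face} $(I,v)$ is the subvariety of $\Omega$ where $x_i=a_{i,v_i}$ for all $i\in I$. A \emph{vertex} is a face with $I=\{1,\dots,r\}$, and is denoted by $v$.
\end{defn}

Choose a dense open $T\subset\A^{rd}_K$ on which the following hold. For each $i$ the $a_{i,l}$ are distinct. Each vertex is a point of $\Omega$, and the lines through it parallel to the axes are general. The \'etale and Betti homology groups of the faces and of $(\Omega,Y_a)$ form local systems. Let $\cF_v$ be the local system on $T$ given by the stalk of $\cF$ at the vertex $v$, and define $\cM$ by
$$\cM_a\underset{\text{def}}{=}H_r(\Omega,Y_a).$$
As $Y_a$ is affine of dimension $r-1$ we have $H_r(Y_a)=0$. So $P$ embeds in $\cM$ as a geometrically constant local system.

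The Mayer-Vietoris resolution gives a spectral sequence
$$E^1_{c,b}=\bigoplus_{\#I=c}\ \bigoplus_vH_b\bigl(\text{face }(I,v)\bigr)\ \Longrightarrow\ H_{b+c}(\Omega,Y_a)$$
with an edge map, the iterated boundary,
$$\partial=(\partial_v)_v:\cM\longrightarrow\bigoplus_v\cF_v .$$
Its kernel and cokernel are successive extensions of subquotients of the terms $E^1_{c,b}$ with $c<r$, each term being used at most once. There are $O(d^{r-1})$ faces other than vertices. They are fibres of the projections $\Omega\to\A^I$, so their Betti numbers are bounded by constructibility. We record the two consequences:
\begin{itemize}
\item[(A)] Every composition factor of $\Ker\partial$ occurs in the homology of a face that is not a vertex.
\item[(B)] The ranks of $\Ker\partial$ and $\Coker\partial$ are at most $c_0d^{r-1}$, with $c_0$ independent of $d$.
\end{itemize}
The same holds in Betti homology.

\begin{lem}
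\label{gridGMlem}
After shrinking $T$, the local systems $\cM$ and $\cF_v$ are de Rham, with $\D(\cM)^\nabla\simeq M$ and $\D(\cF_v)^\nabla\simeq F_v$. If $a\in T(K)$ has coordinates in $k$ then $\cM_a\in\Geo_k(K)$.
\end{lem}

\begin{proof}
Let $\cX\to\Omega\times T$ be the fibre product of the $m$ pullbacks of $\cE$ and of the $r$ families of conics $u_iu_i'=\prod_l(x_i-a_{i,l})$. The polynomials on the right have simple roots, so $\cX\to T$ is smooth. The group $\{\pm1\}^{m+r}$ acts by inversion on the elliptic curves and by exchanging $u_i$ and $u_i'$. By~\eqref{conic}, the part of $H^{2r+m}(\cX_a)$ on which each generator acts by $-1$ is
$$H^r(\Omega,Y_a;\cF)(-r)=\cM_a^\vee(-m-r).$$
This holds in families, and in Betti cohomology too. Now apply lemmas~\ref{GMlem} and~\ref{hyplem}. For $\cF_v$ apply lemma~\ref{GMlem} to the elliptic curves over the vertex.
\end{proof}

\subsection{The monodromy at a vertex}
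\label{sec:vertex}
The rest of this section is topological. We use two simple observations. First, a loop in $T(\C)$ along which the coordinates defining a face stay fixed acts trivially on the homology of that face. Second:
\begin{itemize}
\item[(C)] If finitely many normal subgroups of a group $\Gamma$ have Zariski dense image under a morphism $\Gamma\to\mathsf G$, then so does their intersection.
\end{itemize}
Indeed $[\Gamma_1,\Gamma_2]\subseteq\Gamma_1\cap\Gamma_2$ and $[\mathsf G,\mathsf G]=\mathsf G$.

Call two vertices $v,w$ \emph{opposite} if $v_i\neq w_i$ for all $i$. Their \emph{box} is the product of real segments $\prod_i[a_{i,v_i},a_{i,w_i}]\subset\C^r$. Let $T_{v,w}$ be the set of $a\in T(\C)$ for which the box lies in $\Omega(\C)$. It is open and nonempty. It is also connected: the corresponding subset of $\C^{rd}$ is connected, as one sees by shrinking the box to a corner, and we only remove from it a proper algebraic subset. The boundary of the box lies in $Y_a$, and a vector of $F_v$ extends to a section of $F$ over the box. This defines a morphism of local systems on $T_{v,w}$
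$$\beta_{v,w}:F_v\longrightarrow M\qquad\text{with}\qquad\partial_v\beta_{v,w}=\pm\,{\rm Id}.$$
In particular $\partial_v$ is surjective.

Fix $a\in T(\C)$ and view local systems as representations of $\Gamma=\pi_1(T(\C),a)$. Let $\fh$ be the Lie algebra of the Zariski closure of the image of $\Gamma$ in ${\rm GL}(M)$.

\begin{prop}
\label{vertexprop}
Let $v$ be a vertex.
\begin{itemize}
\item[(a)] $F_v$ is irreducible and is not a composition factor of $\Ker\partial_v$. There is a smallest subrepresentation $R_v\subseteq M$ such that $\partial_v(R_v)=F_v$.
\item[(b)] Put $R_v'=R_v\cap\Ker\partial_v$. Then $R'_v\subseteq\fh z$ for every $z\in M$ with $\partial_vz\neq0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\Gamma_i$ be the normal subgroup of $\Gamma$ generated by the loops along which only $a_{i,v_i}$ moves. The vertex $v$ then moves in a cofinite subset of a general line, so $\Gamma_i$ acts on $F_v$ through a dense subgroup of $\mathsf G$. By (C) so does $\Gamma'=\bigcap_i\Gamma_i$. The equations of any face other than $v$ omit some $a_{i,v_i}$, so $\Gamma'$ acts trivially on its homology. By (A) the group $\Gamma'$ acts trivially on every composition factor of $\Ker\partial_v$. This proves the first assertion. A subrepresentation $R$ thus maps onto $F_v$ if and only if $F_v$ is not a composition factor of $M/R$. This condition is stable under intersection, whence (a).

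The Zariski closure of $\Gamma'$ in ${\rm GL}(M)$ acts unipotently on $\Ker\partial_v$, and maps onto $\mathsf G$ with unipotent kernel. A Levi subalgebra $\fs\subseteq\fh$ of its Lie algebra therefore kills $\Ker\partial_v$ and maps isomorphically onto $\fg={\rm Lie}\,\mathsf G$. By complete reducibility $M=\fs M\oplus\Ker\partial_v$. Put
$$\fa=\{u\in\fh\mid u(\Ker\partial_v)=0\},\qquad\fn=\{u\in\fa\mid uM\subseteq\Ker\partial_v\}.$$
As $\fh$ acts on $F_v$ through $\fg$ we have $\fa=\fs\oplus\fn$. The group $\Gamma$ normalises $\fa$, so $\fa M=\fs M\oplus\fn M$ is a subrepresentation. It maps onto $F_v$, hence contains $R_v$. Therefore $R_v'\subseteq\fn M$.

View $\fn$ inside $\Hom(F_v,\Ker\partial_v)$. For $u\in\fn$ and $s\in\fs$ we have $su=0$, so $us=[u,s]\in\fn$. Thus $\fn$ is a right module over the associative algebra generated by $\fg$, and this algebra is ${\rm End}(F_v)$ by irreducibility. If $\partial_vz\neq0$ it follows that $\fn M=\fn z\subseteq\fh z$.
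\end{proof}

\subsection{Blocks}
\label{sec:blocks}
A \emph{block} of size $d_0$ is a set of vertices $B=B_1\times\dots\times B_r$, where each $B_i\subseteq\{1,\dots,d\}$ has $d_0$ elements.

\begin{prop}
\label{blockprop}
There is an integer $d_0\geq2$, independent of $d$, such that $P_\C\subseteq\sum_{v\in B}R_v'$ for every block $B$ of size $d_0$.
\end{prop}

\begin{proof}
For a block $B$ put $R_B=\sum_{v\in B}R_v$. We first show that $\beta_{v,w}$ takes its values in $R_B$ when $v,w\in B$ are opposite. As $T_{v,w}$ is connected we may check this at a base point of our choice.

Pick $x\in\Omega(\C)$ such that the $r$ lines through $x$ parallel to the axes are general. In each line choose finitely many loops based at $x$ that generate $\pi_1(\Omega(\C),x)$. Take $a\in T(\C)$ whose box is so close to $x$ that it stays in $\Omega(\C)$ when translated along these loops. Translation along a loop in the $i$th line moves only $a_{i,v_i}$ and $a_{i,w_i}$. The complex plane through $a$ where only these two coordinates vary meets $T(\C)$ in a dense Zariski open set. After a small perturbation in this plane we thus get a loop in $T_{v,w}$. Let $\Lambda_i$ be the normal subgroup of $\pi_1(T_{v,w},a)$ generated by the loops so obtained. It acts on $F_v$ through a dense subgroup of $\mathsf G$, and by (C) so does $\Lambda=\bigcap_i\Lambda_i$.

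On the other hand $\Lambda_i$ acts trivially on the homology of a face $(I,v')$ if $i\notin I$, and on $F_{v'}$ if $v'_i\notin B_i$. By (A) and proposition~\ref{vertexprop}(a), each composition factor of $M/R_B$ occurs in the homology of a face that is not a vertex, or is some $F_{v'}$ with $v'\notin B$. So $\Lambda$ acts unipotently on $M/R_B$. Since it acts irreducibly and nontrivially on $F_v$, the map $F_v\to M/R_B$ induced by $\beta_{v,w}$ is zero.

\medskip
Next we decompose cycles into boxes. Subdivide $\C$ into squares by the lattice $\varepsilon\Z[\sqrt{-1}]$ and give $\C^r$ the product cell structure. A basis of $P_\C$ is represented by cycles with compact support. So for small $\varepsilon$ there is a finite subcomplex $Z\subset\Omega(\C)$ such that $H_r(Z)\to P_\C$ is onto. Let $A\subset\C$ be a finite set of lattice points containing all coordinates of the $0$-cells of $Z$, and put $d_0=\#A$. We may assume $d_0\geq2$. None of these choices involves $d$.

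Let $B$ have size $d_0$ and choose bijections $A\simeq B_i$. As $T(\C)$ is dense there is $a\in T(\C)$ such that $a_{i,l}$ is very close to the point of $A$ corresponding to $l$, for all $i$ and all $l\in B_i$. Let $h_i$ send each point of $A$ to the corresponding $a_{i,l}$, and extend it affinely on edges and bilinearly on squares. Then $h=\prod_ih_i$ maps $Z$ into $\Omega(\C)$ and is homotopic there to the inclusion. Hence each class in $P_\C$ is the image under $h$ of a cellular $r$-cycle of $Z$. An $r$-cell is a product of $r$ cells of $\C$. If one factor is a point, $h$ maps the cell into $Y_a$. Otherwise all factors are edges, and $h$ maps it onto the box of two opposite vertices of $B$. So the image of $P_\C$ in $M_a$ lies in the sum of the images of the $\beta_{v,w}$ with $v,w\in B$ and $a\in T_{v,w}$. By the first part $P_\C\subseteq R_B$ at $a$, hence on all of $T(\C)$.

\medskip
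Finally $R_B/\sum_{v\in B}R_v'$ is a quotient of $\bigoplus_{v\in B}F_v$ and has no nonzero invariant vector. Since $\Gamma$ fixes $P_\C$, the image of $P_\C$ in this quotient is zero.
\end{proof}

\section{Extensions arising from geometry}
\label{sec:ext}

\subsection{The image of the exponential}
\label{sec:eff}
No semisimplicity hypothesis is needed in the following result.

\begin{thm}
\label{expthm}
Let $0\to W\to E\to\Qp\to0$ be an extension whose class lies in $H^1_e(K,W)$. If $W\in\Geo_k(K)$ then $E\in\Geo_k(K)$.
\end{thm}

\begin{proof}
By lemma~\ref{permlem} we may assume that $K$ is large as in lemma~\ref{pencillem}, and that $k$ is algebraically closed in $K$, hence dense. Apply lemma~\ref{hyplem} to $W^\vee$ to get $U$, $n$ and $m$, and use the notations of section~\ref{sec:defgrids}. By~\eqref{Pdef} and lemma~\ref{pencillem}(b), $W$ is a subquotient of $P$.

The statement for all classes in $H^1_e(K,P)$ implies the statement for a subrepresentation of $P$, since an extension embeds in its pushout. It then passes to quotients, since $\DdR$ is exact on de Rham representations. So we assume $W=P$. We shall find a grid $a$ with coordinates in $k$ such that
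\begin{equation}
\label{efface}
H^1_e(K,P)\longrightarrow H^1(K,\cM_a)\quad\text{is the zero map.}
\end{equation}
Then $E$ embeds in its pushout $\cM_a\oplus\Qp$, which lies in $\Geo_k(K)$ by lemma~\ref{gridGMlem}.

\medskip
We first choose the grid. Put $c_1=([K:\Qp]+3)c_0$, with $c_0$ as in (B). Take a multiple $d$ of $d_0$ such that
$$(d/d_0)^r>c_1d^{r-1}.$$
By lemma~\ref{pencillem}(a) there is a product of $p$-adic discs in $\Omega(K)$, for the coordinates $x_i$, on which all $m$ elliptic curves are Tate curves. The set $\cU$ of $a\in T(K)$ all of whose vertices lie in this product is open and nonempty. For $a\in\cU$ we have $H^0(K,\cF_{v,a})\neq0$ for every $v$. Apply proposition~\ref{expprop} to $\cM$ and $\cU$. Take $a\in\cU'$ with coordinates in $k$, and let $S\subseteq\DdR(\cM_a)$ be the subspace it provides.

\medskip
Next we count invariants. Local duality and Tate's Euler characteristic formula give $\dim H^1(K,V)\leq([K:\Qp]+2)\dim V$ for every representation $V$. Consequently the cokernel of
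$$H^0(K,\cM_a)\longrightarrow\bigoplus_vH^0(K,\cF_{v,a})$$
has dimension at most
$$\dim(\Coker\partial)_a+\dim H^1\bigl(K,(\Ker\partial)_a\bigr)\leq c_1d^{r-1}.$$
Each summand on the right of the map is nonzero. So $\partial_v$ vanishes on $H^0(K,\cM_a)$ for at most $c_1d^{r-1}$ vertices $v$. The vertices can be partitioned into $(d/d_0)^r$ blocks of size $d_0$, and one of these blocks, say $B$, contains no such vertex. For each $v\in B$ pick $z_v\in H^0(K,\cM_a)$ with $\partial_vz_v\neq0$.

\medskip
We now transport the subobjects $R_v$ to the \'etale side. The local system $M$ and the map $\partial_v$ are defined over $\Q$, and their $\Qp$-linear extensions are $\cM$ and $\partial_v$ on $T_\C$. By its minimality $R_v$ is stable under ${\rm Aut}(\C)$ acting on coefficients, so it is defined over $\Q$. Its $\Qp$-linear extension $\cR_v$ is the smallest sub-local system of $\cM$ on $T_{\Qpa}$ mapping onto $\cF_v$. By uniqueness it is stable under the arithmetic fundamental group, and so is a local system on $T$. Put $\cR_v'=\cR_v\cap\Ker\partial_v$. Proposition~\ref{blockprop} and the exactness of $\DdR$ give
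\begin{equation}
\label{incl}
\DdR(P)\subseteq\sum_{v\in B}\DdR(\cR'_{v,a}).
\end{equation}

Identify $\D(\cM)^\nabla$ with $M$ by lemma~\ref{gridGMlem}. Then $\D(\Ker\partial_v)^\nabla$ is the kernel of a surjection of $M$ onto a local system isomorphic to $F_v$. By proposition~\ref{vertexprop}(a) it is the kernel of $\partial_v$ on $M$. The subobject $\D(\cR_v)^\nabla$ is not contained in this kernel, so it contains $R_v$, and the two are equal because they have the same rank. Hence $\D(\cR'_v)^\nabla=R'_v$. For $v\in B$, propositions~\ref{vertexprop}(b) and~\ref{expprop} now yield
$$\C\otimes_K\DdR(\cR'_{v,a})\subseteq\fh_az_v\subseteq\C\otimes_KS.$$
Together with~\eqref{incl} this gives $\DdR(P)\subseteq S$. Since the exponential of $\cM_a$ kills $S$, we obtain~\eqref{efface}.
\end{proof}

\subsection{Semistable extensions}
\label{sec:st}
The monodromy operator can be absorbed by a symmetric power of a Tate curve.

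\begin{prop}
\label{stprop}
Let $0\to W\to E\to\Qp\to0$ be an exact sequence of semistable representations with $W\in\Geo_k(K)$, and let $p^f$ be the order of the residue field of $K$. If $1$ lifts to a vector of $\Dst(E)$ fixed by $\varphi^f$, then $E\in\Geo_k(K)$.
\end{prop}

\begin{proof}
Averaging the given lift under $1,\varphi,\dots,\varphi^{f-1}$ we get a lift $e$ with $\varphi e=e$. Enlarge $K$ so that $E_0$ is a Tate curve, choose $b$ with $N^{b+1}e=0$, and put $\Sigma=\Sym^bH^1(E_0)\in\Geo_k(K)$. The module $\Dst(\Sigma)$ has a basis $e_0,\dots,e_b$ with
$$\varphi e_i=p^ie_i,\qquad Ne_0=0,\qquad Ne_i=e_{i-1}\quad(i\geq1),$$
where $e_0$ spans a trivial subrepresentation of $\Sigma$. The subrepresentation $E'=W\otimes\Sigma+E\otimes e_0$ of $E\otimes\Sigma$ is an extension of $\Qp$ by $W\otimes\Sigma$, and it contains $E$. The vector
$$e'=\sum_{i=0}^b(-1)^iN^ie\otimes e_i$$
lies in $\Dst(E')$ and lifts $1$, because $Ne\in\Dst(W)$. The relation $N\varphi=p\varphi N$ gives $\varphi e'=e'$, and $Ne'$ telescopes to $0$. So $e'\in\Dcr(E')^{\varphi=1}$ and the class of $E'$ lies in $H^1_e(K,W\otimes\Sigma)$. By theorem~\ref{expthm} we have $E'\in\Geo_k(K)$, hence $E\in\Geo_k(K)$.
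\end{proof}

\subsection{The main theorem}
\label{sec:thm}

\begin{thm}
\label{mainthm}
Let $K$ be a finite extension of $\Qp$ and $k$ a subfield of $K$. Let $V$ be a de Rham representation of $G_K$ with semisimple Frobenius. Then the conditions
\begin{itemize}
\item[(i)] $V$ is a subquotient of $H^i(X)(m)$ for a variety $X$ over $k$ and integers $i,m$
\item[(ii)] Every composition factor of $V$ has property {\rm(i)}
\end{itemize}
are equivalent, and $X$ may be taken smooth and affine. If the Zariski closure of the image of $G_K$ in ${\rm GL}(V)$ has a solvable identity component, they are also equivalent to
\begin{itemize}
\item[(iii)] The Frobenius eigenvalues of $V$ are Weil numbers.
\end{itemize}
\end{thm}

\begin{proof}
Clearly (i) implies (ii). That it implies (iii), and the assertion on $X$, were seen in section~\ref{sec:hyp}.

Assume (ii). Subquotients of $V$ are de Rham with semisimple Frobenius. By induction on the length we may thus suppose given an exact sequence
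$$0\longrightarrow V'\longrightarrow V\longrightarrow V''\longrightarrow0$$
with $V',V''\in\Geo_k(K)$ and $V''\neq0$. By lemma~\ref{permlem}(c) we may also suppose $V$ semistable. Let $E\subseteq\Hom(V'',V)$ consist of the maps whose composite with $V\to V''$ is a scalar. It is an extension of $\Qp$ by $\Hom(V'',V')$, and the latter lies in $\Geo_k(K)$ by lemmas~\ref{permlem} and~\ref{hyplem}. Being a subobject of $V''^\vee\otimes V$, the representation $E$ is semistable with semisimple Frobenius. So $1$ lifts to a vector of $\Dst(E)$ fixed by Frobenius, and $E\in\Geo_k(K)$ by proposition~\ref{stprop}. Evaluation $E\otimes V''\to V$ is surjective, which proves (i).

Assume now (iii) and the solvability hypothesis. By the Lie-Kolchin theorem $\Qpa\otimes V$ is triangular on $G_{K'}$ for some finite extension $K'/K$. Each composition factor of $V_{\mid G_{K'}}$ then becomes a direct sum of characters over $\Qpa$, and lies in $\Geo_\Q(K')$ by proposition~\ref{charprop}. The first part gives $V_{\mid G_{K'}}\in\Geo_\Q(K')$. Hence $V\in\Geo_\Q(K)\subseteq\Geo_k(K)$.
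\end{proof}

\begin{rem}
The unramified two-dimensional representation on which Frobenius acts by a nontrivial unipotent matrix satisfies (ii) and (iii). So the semisimplicity hypothesis cannot be removed unless Frobenius fails to be semisimple on some $H^i(X)$.
\end{rem}

\begin{rem}
The irreducible input in (ii) may come from any source. For instance let $K=\Qp$ with $p$ odd. Then (ii) holds with $k=\Qp$ if each composition factor of $V$ occurs in a tensor product of representations satisfying the conditions of the main theorem of~\cite{Vo1} or those of proposition~\ref{charprop}.
\end{rem}

\begin{cor}
\label{ordcor}
Let $0=V_0\subset V_1\subset\dots\subset V_s=V$ be representations of $G_K$ with $V_i/V_{i-1}\simeq\chi_i(n_i)$, where the $\chi_i$ are unramified characters and $n_1>\dots>n_s$. Then $V$ arises from geometry if and only if the values of the $\chi_i$ at Frobenius are Weil numbers. In this case it arises from a smooth affine variety over $\Q$.
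\end{cor}

\begin{proof}
Such an ordinary representation is semistable~\cite{PR}. Its Frobenius eigenvalues have distinct valuations, so Frobenius is semisimple.
\end{proof}

\begin{ex}
Let $\alpha\in\Z_p^\times$ be the unit root of an ordinary elliptic curve over $\mathbb F_p$, and let $\chi$ be the unramified character of $G_{\Qp}$ with Frobenius eigenvalue $\alpha^5$. The nonsplit extension of $\Qp$ by $\chi(2)$ is crystalline and arises from geometry. Yet its subobject has Frobenius weight $1$ and its quotient has weight $0$. So the Frobenius weights of a crystalline representation arising from geometry need not come from an increasing filtration by subrepresentations.
\end{ex}

\begin{cor}
\label{BKcor}
Let $W\in\Geo_k(K)$ have no root of unity among its Frobenius eigenvalues. Then every class in $H^1_g(K,W)$ defines an object of $\Geo_k(K)$. This applies to $W=H^i(X)(m)$ with $i\neq2m$, for $X$ smooth and projective over $k$ with good reduction over $K$.
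\end{cor}

\begin{proof}
The extension $E$ is de Rham, so we may assume it semistable. As $\varphi^f-1$ is bijective on $\Dst(W)$, the vector $1$ has a lift fixed by $\varphi^f$, and proposition~\ref{stprop} applies. In the last case the eigenvalues have weight $i-2m\neq0$ by~\cite{Ka-Me}.
\end{proof}

\begin{rem}
Corollary~\ref{BKcor} covers the extensions by $H^2(X)(2)$ which, by~\cite{As-Sa}, are not in the image of the regulator. There is no conflict. Our extensions are cut out of the realisation of a larger motive by $\Qp$-linear conditions, and need not be realisations of extensions of motives themselves.
\end{rem}

\end{document}
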